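\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Multiplicity one modulo $p$\\ for $\GL_n$ in $\GL_{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
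\maketitle

\begin{abstract}
Let $F$ be a non-archimedean local field of residue characteristic $p$. We study the restriction to $\GL(n,F)$ of an irreducible admissible representation of $\GL(n+1,F)$ over an algebraically closed field of the same characteristic $p$. We show that the restriction has a largest finitely generated quotient, that this quotient has finite length, and that none of its composition factors is repeated. In particular, the multiplicity one theorem of Aizenbud, Gourevitch, Rallis and Schiffmann holds modulo $p$, for all $n$, $p$ and $F$.

We also list the irreducible quotients of the restriction, and we deduce a multiplicity bound for $p$-adic Banach representations.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field, of any characteristic, whose residue field has characteristic $p$. Let $C$ be an algebraically closed field of characteristic $p$. Unless we say otherwise, representations are smooth and have coefficients in $C$. Put $G_n:=\GL(n,F)$. For $n\geq1$ we embed $G_n$ in $G_{n+1}$ by $g\mapsto\diag(g,1)$. Our aim is the following theorem.

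\begin{theorem}\label{Goal}
Let $\pi$ be an irreducible admissible representation of $G_{n+1}$. Then $\pi|_{G_n}$ has a finitely generated quotient through which every other finitely generated quotient factors. This quotient has finite length, and its composition factors are admissible and pairwise non-isomorphic.
\end{theorem}

Multiplicity one is a consequence.

\begin{theorem}\label{MultOne}
Let $\pi$ be an irreducible admissible representation of $G_{n+1}$, and let $\rho$ be any irreducible representation of $G_n$. Then
$$\dim_C\Hom_{G_n}(\pi|_{G_n},\rho)\leq1.$$
\end{theorem}

Theorem \ref{main} below says exactly when this dimension is $1$.

For complex coefficients and $F$ of characteristic zero, Theorem \ref{MultOne} was proved by Aizenbud and Gourevitch \cite{AG}, building on work of Rallis and Schiffmann; see \cite{AGRS}. Mezer \cite{Me1,Me2} removed the condition on $F$, and Chan \cite{Ch} determined when the complex multiplicity is non-zero. For coefficients of characteristic $\ell\neq p$ the inequality can fail \cite{SV}.

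In characteristic $p$, the earlier work known to us concerns $\GL(2)$. Morra \cite{Mo} studied restriction to non-split tori of $\GL(2,\Q_p)$. The closest result is that of Chen and Wang \cite{CW}. They compute the branching from $\GL(2,F)$ to maximal tori in all homological degrees, assuming $F=\Q_p$ when $\pi$ is supersingular. Further vanishing theorems for $\GL(2)$ are in \cite{Fa,LWY,WY}.

The complex theorem is derived from the transposition invariance of $G_n$-invariant distributions on $G_{n+1}$. That statement is also true over $C$ (section \ref{SecDist}), but there it does not lead to multiplicity one. There is no Haar measure with values in $C$, and an infinite-dimensional irreducible admissible representation has zero smooth dual \cite[Theorem 6.4]{AHV2}. So the Gelfand--Kazhdan argument is not available, and we use a different method.

Theorem \ref{Goal} has an application in characteristic zero. Let $E$ be a finite extension of $\Q_p$, with ring of integers $\cO_E$ and with residue field embedded in $C$. A \emph{reduction} of a unitary $E$-Banach representation $\Pi$ is the smooth representation $\Pi^\circ\otimes_{\cO_E}C$, where $\Pi^\circ$ is an invariant open bounded lattice.

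\begin{theorem}\label{Banach}
Suppose that $F$ is a finite extension of $\Q_p$. Let $\Pi$ be a unitary $E$-Banach representation of $G_{n+1}$ with a reduction of finite length $l$ whose composition factors are admissible. Let $\Sigma$ be a topologically irreducible admissible unitary $E$-Banach representation of $G_n$ whose continuous endomorphisms are scalars. Then
$$\dim_E\Hom^{\mathrm{cont}}_{G_n}(\Pi,\Sigma)\leq l.$$
In particular, multiplicity one holds for $\Pi$ if its reduction is irreducible.
\end{theorem}

We leave two questions open. We do not know whether the bound $l$ can be replaced by $1$ for all absolutely irreducible $\Pi$. We also do not treat irreducible representations $\pi$ that are not admissible. These exist in characteristic $p$, and they can violate Schur's lemma \cite{LS}, so for them the natural question concerns the dimension over $\End(\rho)$.

\subsection{Reformulation of the main theorem}\label{SecNot}

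A \emph{segment} of degree $d\geq1$ is a representation of $G_d$ of one of two kinds:
\begin{itemize}
\item a character $\eta\circ\det$, where $\eta$ is a smooth character of $F^\times$;
\item a supersingular (equivalently, supercuspidal) irreducible admissible representation, with $d\geq2$.
\end{itemize}
Let $\Delta=(\Delta_1,\dots,\Delta_k)$ be a sequence of segments of degrees $d_1,\dots,d_k$. Put $s_0:=0$ and $s_i:=d_1+\dots+d_i$, and call $s_k$ the degree of $\Delta$. Let $P_\Delta\subset G_{s_k}$ be the group of block upper triangular matrices of type $(d_1,\dots,d_k)$, and put
$$M(\Delta):=\Ind_{P_\Delta}^{G_{s_k}}(\Delta_1\otimes\dots\otimes\Delta_k).$$
Induction is not normalized.

An index $j$ is a \emph{link} if $\Delta_j$ and $\Delta_{j+1}$ are characters attached to the same $\eta$. In that case $\Delta^{(j)}$ is the sequence in which these two are merged into the character $\eta\circ\det$ of degree $d_j+d_{j+1}$. As spaces of functions on the group, $M(\Delta^{(j)})\subset M(\Delta)$. Put
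$$R(\Delta):=\sum_{j\text{ a link}}M(\Delta^{(j)}),\qquad L(\Delta):=M(\Delta)/R(\Delta).$$
Every irreducible admissible representation is $L(\Delta)$ for a unique $\Delta$ (Theorem \ref{Class}).

If $\Delta_i$ is a character $\eta\circ\det$, let $\partial_i\Delta$ be obtained by replacing it with the character $\eta\circ\det$ of degree $d_i-1$, or by omitting it if $d_i=1$. The \emph{string} of $i$ is the largest interval of indices containing $i$ in which all the segments are characters attached to $\eta$. We call $i$ \emph{removable} if $\Delta_i$ is a character and either $d_i\geq2$, or all the segments in the string of $i$ have degree $1$.

Let $\fp$ be the maximal ideal of the ring of integers of $F$. For $r\geq1$ put
$$A_r:=\{\diag(1,\dots,1,t)\mid t\in1+\fp^r\}.$$
The size of the matrices will be clear from the context. For a representation $\pi$ of $G_{n+1}$, the space of coinvariants $\pi_{A_r}$ is a representation of $G_n$. We write $D(\pi):=\pi_{A_1}$.

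\begin{theorem}\label{main}
Let $\Delta$ have degree $n+1$ and let $\pi=L(\Delta)$.\\
(i) The natural map $\pi_{A_r}\to D(\pi)$ is bijective for every $r\geq1$.\\
(ii) $D(\pi)$ has finite length, and its composition factors are admissible and pairwise non-isomorphic.\\
(iii) The irreducible quotients of $D(\pi)$ are exactly the $L(\partial_i\Delta)$ with $i$ removable.
\end{theorem}

In section \ref{Reform} we show that $D(\pi)$ is the quotient in Theorem \ref{Goal}. Thus (iii) is the complete list of irreducible quotients of $\pi|_{G_n}$. For example, the Steinberg representation of $G_{n+1}$ has exactly one, the Steinberg representation of $G_n$. In general $D(\pi)$ is not semisimple. If $\pi$ is the space of locally constant functions on $\mathbb P^2(F)$ modulo constants, then $D(\pi)$ is the space of locally constant functions on $\mathbb P^1(F)$.

\subsection{Sketch of the proof}

The group $A_r$ is pro-$p$, and $p=0$ in $C$. Therefore the $A_r$-coinvariants of an induced representation see only the fixed points of $A_r$ on the flag variety. This is the principle behind Smith theory; compare \cite{TV}. It gives a Leibniz rule for $D$, of the same shape as the rule of Bernstein and Zelevinsky for derivatives \cite{BZ2}: the space $D(M(\Delta))$ is a direct sum with one term for each segment.

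A character contributes $M(\partial_i\Delta)$. A supersingular segment contributes nothing, by the following lemma.

\begin{lemma}[Key lemma]
If $\sigma$ is a supersingular segment, then $\sigma_{A_r}=0$ for all $r\geq1$.
\end{lemma}

Since $D$ is right exact, we obtain a presentation of $D(L(\Delta))$. The summands $M(\partial_i\Delta)$ can have composition factors in common. We show that the relations coming from the links identify all the copies of any one factor.

For the key lemma, we evaluate an invariant functional on the translates of a pro-$p$ Iwahori eigenvector. These translates are indexed by lattice chains. The Hecke relations express the value at a chain through the values at neighbouring chains. We use them to move to chains at which an $A_1$-orbit of size divisible by $p$ forces the value to vanish. For $\GL(2)$, the use of Hecke relations to study a restriction goes back to Pa\v{s}k\={u}nas \cite{Pa}, and the lemma is close to the results of \cite{CW,LWY,WY}.

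\section{Preliminaries and notations}

Let $\cO$ be the ring of integers of $F$, let $\varpi$ be a uniformizer, and put $q:=|\cO/\fp|$. A smooth $C$-valued character of a pro-$p$ group is trivial. By Schur's lemma, an irreducible admissible representation of $G_d$ has only scalar endomorphisms. Hence the scalar matrices with entry in $1+\fp$ act trivially on it.

We use the language of $l$-spaces and $l$-sheaves of \cite{BZ1}, with coefficients in $C$. We write $\Sc(Y,\cF)$ for the space of compactly supported sections of $\cF$ over $Y$.

\begin{lemma}[Localization]\label{Loc}
Let a pro-$p$ group $K$ act continuously on an $l$-space $Y$, and let $\cF$ be a $K$-equivariant $l$-sheaf on $Y$. Let $Z\subset Y$ be a closed invariant subset containing all the finite orbits. Then restriction induces an isomorphism $\Sc(Y,\cF)_K\to\Sc(Z,\cF)_K$.
\end{lemma}

\begin{proof}
Restriction is surjective with kernel $\Sc(Y\setminus Z,\cF)$, and coinvariants are right exact. So it suffices to show that $\Sc(Y,\cF)_K=0$ when all the orbits are infinite.

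Let $f\in\Sc(Y,\cF)$ be fixed by the open subgroup $K'$, and let $y\in Y$. The stabilizer of $y$ in $K'$ is a proper closed subgroup, so it lies in a proper open subgroup $K''\subset K'$. The index $[K':K'']$ is divisible by $p$. The compact sets $\gamma K''y$, for $\gamma\in K'/K''$, are pairwise disjoint. Hence $K''y$ has a $K''$-stable compact open neighbourhood $U$ whose translates $\gamma U$ are pairwise disjoint. Let $\Omega_y$ be their union. For every $K'$-stable compact open $\Omega\subset\Omega_y$ we have
$$1_\Omega f=\sum_{\gamma\in K'/K''}\gamma(1_{\Omega\cap U}f).$$
The image of this in the coinvariants is a multiple of $[K':K'']$, hence zero. The support of $f$ is covered by finitely many $\Omega_y$, and therefore by finitely many disjoint sets $\Omega$ of this kind. So the image of $f$ is zero.
\end{proof}

\begin{notation}
We write $\Gamma\leq\Delta$ if $\Gamma$ is obtained from $\Delta$ by merging along links zero or more times. In that case $M(\Gamma)\subset M(\Delta)$, and $M(\Gamma)\subset R(\Delta)$ if $\Gamma\neq\Delta$.
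\end{notation}

We use the classification of Herzig \cite{He} and Abe--Henniart--Herzig--Vign\'eras \cite{AHHV} in the following form.

\begin{theorem}[Classification]\label{Class}
(i) The map $\Delta\mapsto L(\Delta)$ is a bijection from the sequences of segments of degree $d$, with segments taken up to isomorphism, onto the isomorphism classes of irreducible admissible representations of $G_d$.\\
(ii) $M(\Delta)$ has finite length. Its composition factors are the $L(\Gamma)$ with $\Gamma\leq\Delta$, each occurring once.\\
(iii) $R(\Delta)$ is the unique maximal proper subrepresentation of $M(\Delta)$.
\end{theorem}

This is \cite[Theorems 3.1 and 3.2]{AHV1} for $\GL(d)$. In the notation there, $L(\Delta)=I_G(P,\sigma,P_\Delta)$, where $(P,\sigma)$ is obtained by cutting each character segment into segments of degree $1$.

\begin{notation}[Chains]
Let $d\geq2$. A \emph{chain} is a family $\Lambda=(\Lambda_i)_{i\in\Z}$ of $\cO$-lattices in $F^d$ such that $\Lambda_{i+1}$ has index $q$ in $\Lambda_i$ and $\Lambda_{i+d}=\varpi\Lambda_i$. The group $G_d$ acts transitively on chains. Let $I_1(\Lambda)$ be the pro-$p$ group of elements that stabilize $\Lambda$ and act trivially on every $\Lambda_i/\Lambda_{i+1}$.

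Let $j\in\Z$, considered modulo $d$. A \emph{$j$-neighbour} of $\Lambda$ is a chain $\Lambda'\neq\Lambda$ with $\Lambda'_i=\Lambda_i$ for all $i\not\equiv j$. There are $q$ of them. They correspond to the lines other than $\Lambda_j/\Lambda_{j+1}$ in the plane $\Lambda_{j-1}/\Lambda_{j+1}$.
\end{notation}

\begin{notation}[Hecke operators]
Extend the standard basis $x_1,\dots,x_d$ of $F^d$ to all integer indices by $x_{i+d}=\varpi x_i$. Put $\Lambda^0_i:=\cO x_i+\dots+\cO x_{i+d-1}$. Let $I$ be the stabilizer of $\Lambda^0$ and let $I_1:=I_1(\Lambda^0)$.

Embed $\SL(2,\cO)$ in $G_d$ by letting it act on the ordered pair $(x_j,x_{j-1})$ and fix the $x_i$ with $i\not\equiv j,j-1$. Let $u_j(c)$, $h_j(c)$ and $n_j$ be the images of
$$\begin{pmatrix}1&c\\0&1\end{pmatrix},\qquad\begin{pmatrix}c&0\\0&c^{-1}\end{pmatrix},\qquad\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
Then $u_j(c)\in I_1$, and the $j$-neighbours of $\Lambda^0$ are the chains $u_j(c)n_j\Lambda^0$ for $c\in\cO/\fp$. For an $I_1$-fixed vector $v$ put
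$$T_jv:=\sum_{c\in\cO/\fp}u_j(c)n_jv.$$
\end{notation}

\begin{definition}\label{DefSS}
A \emph{supersingular vector} is a non-zero vector $v$ on which $I$ acts by a character $\chi$, and such that:\\
(i) for every $j$ we have $T_jv=c_jv$ with $c_j\in\{0,-1\}$;\\
(ii) there is an index $j_0$ with $c_{j_0}=0$;\\
(iii) there is an index $j_1$ such that $c_{j_1}=-1$ or $\chi\circ h_{j_1}$ is non-trivial on $\cO^\times$.
\end{definition}

\begin{theorem}[Ollivier, Vign\'eras]\label{OV}
Every supersingular segment $\sigma$ contains a supersingular vector.
\end{theorem}

Here is how this follows from the published statements. By \cite[Theorem 5.3]{OV}, the non-zero finite-dimensional space $\sigma^{I_1}$ is a supersingular module over the pro-$p$ Iwahori Hecke algebra. Take a simple submodule. By \cite[Theorem 5.14]{Ol} or \cite[Theorem 6.18]{Vi}, it contains a character of the affine subalgebra which is not a twist of the trivial character or of the sign character. The affine subalgebra is generated by $I/I_1$ and the $T_j$. Its characters are the data $(\chi,(c_j))$ with $c_j\in\{0,-1\}$ and with $c_j=0$ whenever $\chi\circ h_j\neq1$. The excluded characters are those for which all the $\chi\circ h_j$ are trivial and all the $c_j$ are equal. Every other character satisfies (ii) and (iii).

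\section{Reformulations of the problem}\label{Reform}

\begin{proposition}\label{Red}
Theorem \ref{main} implies Theorems \ref{Goal} and \ref{MultOne}. The quotient in Theorem \ref{Goal} is $D(\pi)$.
\end{proposition}

\begin{proof}
By Theorem \ref{Class} we may write $\pi=L(\Delta)$. Let $\lambda:\pi\to\rho$ be a $G_n$-map to a finitely generated representation. For large $r$, the central elements $t\cdot1_n\in G_n$ with $t\in1+\fp^r$ fix a finite set of generators of $\rho$. Hence they act trivially on $\rho$. The elements $t\cdot1_{n+1}$ act trivially on $\pi$, and
$$\diag(1_n,t)=(t\cdot1_{n+1})\,\diag(t\cdot1_n,1)^{-1}.$$
So $\lambda$ is $A_r$-invariant, and it factors through $\pi_{A_r}=D(\pi)$. Since $D(\pi)$ has finite length, it is itself finitely generated. This gives Theorem \ref{Goal}.

If $\rho$ is irreducible, we get $\Hom_{G_n}(\pi,\rho)=\Hom_{G_n}(D(\pi),\rho)$. If this space is non-zero, then $\rho$ is admissible and occurs exactly once in $D(\pi)$. By Schur's lemma the dimension is $1$.
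\end{proof}

\section{Proof of the main theorem}

The only property of supersingular segments that we need is the following one. Its proof occupies section \ref{SecKey}.

\begin{lemma}[Key lemma]\label{Key}
Let $d\geq2$, and let $\sigma$ be a representation of $G_d$ generated by a supersingular vector. Then $\sigma_{A_r}=0$ for all $r\geq1$. In particular, this holds for every supersingular segment.
\end{lemma}

Fix $\Delta$ of degree $n+1$, and let $e_1,\dots,e_{n+1}$ be the standard basis of $F^{n+1}$.

\begin{notation}
Let $X$ be the set of indices $i$ for which $\Delta_i$ is a character. For $i\in X$ put $M_i:=M(\partial_i\Delta)$. For $1\leq i\leq k$ define $w_i\in\SL(n+1,F)$ by
$$w_ie_l=e_l\quad(l<s_i),\qquad w_ie_l=e_{l+1}\quad(s_i\leq l\leq n),\qquad w_ie_{n+1}=\pm e_{s_i}.$$
The sign is chosen to make the determinant $1$. For $f\in M(\Delta)$, let $\varepsilon_if$ be the function $h\mapsto f(w_ih)$ on $G_n$.
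\end{notation}

\begin{proposition}[Leibniz rule]\label{Leib}
For every $r\geq1$, the maps $\varepsilon_i$ with $i\in X$ induce an isomorphism of representations of $G_n$
$$M(\Delta)_{A_r}\cong\bigoplus_{i\in X}M_i.$$
\end{proposition}

\begin{proof}
View $M(\Delta)$ as the space of sections of an equivariant sheaf on the flag variety $Y:=P_\Delta\backslash G_{n+1}$. A flag with finite $A_r$-orbit is fixed by a non-trivial element of $A_r$. So each of its members is stable under the projector onto $Fe_{n+1}$ along $F^n$. The flags with the latter property are fixed by $A_r$ and form a closed set $Z$.

Sort these flags by the first member that contains $e_{n+1}$. This splits $Z$ into the $k$ compact $G_n$-orbits $Y_i:=P_\Delta\backslash P_\Delta w_iG_n$. By Lemma \ref{Loc}, $M(\Delta)_{A_r}$ is the direct sum over $i$ of the coinvariants of the space of sections over $Y_i$.

The group $G_n\cap w_i^{-1}P_\Delta w_i$ is the standard parabolic subgroup $P_i\subset G_n$ of type $(d_1,\dots,d_i-1,\dots,d_k)$. The map $\varepsilon_i$ identifies the sections over $Y_i$ with
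$$\Ind_{P_i}^{G_n}\bigl(\Delta_1\otimes\dots\otimes\Delta_i|_{G_{d_i-1}}\otimes\dots\otimes\Delta_k\bigr),$$
where $G_0$ is the trivial group. Since $A_r$ commutes with $G_n$, it acts here on the values of the functions. It does so through the subgroup $A_r\subset G_{d_i}$ acting on the factor $\Delta_i$.

Parabolic induction is exact and commutes with direct sums, so it commutes with these coinvariants. If $\Delta_i$ is supersingular, they vanish by the key lemma. If $\Delta_i$ is a character, then $A_r$ acts trivially and we obtain $M_i$.
\end{proof}

\begin{notation}
For a link $j$ put $N_j:=M(\partial_j(\Delta^{(j)}))$. It is a subrepresentation of both $M_j$ and $M_{j+1}$. For $i\in\{j,j+1\}$ we have
\begin{equation}\label{Nj}
N_j=M_i\ \text{ if }d_i=1,\qquad N_j\subset R(\partial_i\Delta)\ \text{ if }d_i\geq2.
\end{equation}
For $i\in X\setminus\{j,j+1\}$, let $M_{i,j}\subset M_i$ be the space $M(\Gamma)$, where $\Gamma$ is obtained from $\partial_i\Delta$ by merging the segments $\Delta_j$ and $\Delta_{j+1}$. Note that $M_{i,j}\subset R(\partial_i\Delta)$.
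\end{notation}

\begin{proposition}\label{Pres}
For every $r\geq1$, the space $L(\Delta)_{A_r}$ is the quotient of $\bigoplus_{i\in X}M_i$ by the sum, over all links $j$, of the following subrepresentations:\\
(a) $M_{i,j}\subset M_i$, for $i\in X\setminus\{j,j+1\}$;\\
(b) the diagonal copy of $N_j$ in $M_j\oplus M_{j+1}$.
\end{proposition}

\begin{proof}
By right exactness, we have to find the image of $M(\Delta^{(j)})$ in $\bigoplus M_i$ for each link $j$. The matrices $w$ attached to $\Delta^{(j)}$ are the $w_i$ with $i\neq j$. Apply Proposition \ref{Leib} to $\Delta^{(j)}$. It shows that $(\varepsilon_i)_{i\in X\setminus\{j\}}$ maps $M(\Delta^{(j)})$ onto the direct sum of $N_j\subset M_{j+1}$ and the $M_{i,j}$.

It remains to compute $\varepsilon_j$. The matrix $w_jw_{j+1}^{-1}$ has determinant $1$. It permutes $e_{s_j},\dots,e_{s_{j+1}}$ up to sign and fixes the other basis vectors. So it lies in the special linear group of the merged block, on which the merged character is trivial. Hence $\varepsilon_jf=\varepsilon_{j+1}f$ for $f\in M(\Delta^{(j)})$.
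\end{proof}

We also need to know which of the $M_i$ have a given composition factor.

\begin{lemma}\label{Interval}
Let $\Gamma$ be a sequence of segments of degree $n$, and put $J:=\{i\in X\mid\Gamma\leq\partial_i\Delta\}$. Then $J$ is empty or is an interval contained in one string. If $j$ and $j+1$ lie in $J$, then $\Gamma\leq\partial_j(\Delta^{(j)})$.
\end{lemma}

\begin{proof}
Let $\supp\Delta$ be the word obtained from $\Delta$ by replacing each character $\eta\circ\det$ of degree $d$ with $d$ letters $\eta$. A supersingular segment counts as one letter. Put $B(\Delta):=\{s_0,\dots,s_k\}$. For any two sequences, $\Gamma\leq\Gamma'$ holds if and only if $\supp\Gamma=\supp\Gamma'$ and $B(\Gamma)\subset B(\Gamma')$.

The word $\supp\partial_i\Delta$ is obtained from $\supp\Delta$ by deleting a letter. Two deletions give the same word exactly when the two deleted letters and all the letters between them are equal. So $\supp\partial_i\Delta=\supp\partial_{i'}\Delta$ if and only if $i$ and $i'$ lie in the same string.

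For $1\leq i\leq k$ put
$$B_i:=\{s_0,\dots,s_{i-1}\}\cup\{s_i-1,\dots,s_k-1\}.$$
For $i\in X$ this is $B(\partial_i\Delta)$. Fix an integer $t$. We have $t\in B_i$ if and only if $t=s_l$ for some $l<i$, or $t=s_{l'}-1$ for some $l'\geq i$. If $t$ has both of the forms $s_l$ and $s_{l'}-1$, then $l'=l+1$, and $t$ lies in every $B_i$. Thus $\{i\mid t\in B_i\}$ is always an interval, possibly empty. If $J$ is not empty, it is the intersection of a string with these intervals for $t\in B(\Gamma)$. This proves the first claim.

Suppose that $j,j+1\in J$. Then $j$ is a link. Put
$$B':=B(\partial_j(\Delta^{(j)}))=\{s_0,\dots,s_{j-1}\}\cup\{s_{j+1}-1,\dots,s_k-1\}.$$
We have $B_j=B'\cup\{s_j-1\}$ and $B_{j+1}=B'\cup\{s_j\}$. Hence $B(\Gamma)\subset B_j\cap B_{j+1}=B'$. The supports agree, so $\Gamma\leq\partial_j(\Delta^{(j)})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) The presentation in Proposition \ref{Pres}, and the maps $\varepsilon_i$ that define it, do not depend on $r$.

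(ii) By Proposition \ref{Pres} and Theorem \ref{Class}, $D(\pi)$ has finite length and its composition factors have the form $L(\Gamma)$. Fix $\Gamma$ and let $J$ be as in Lemma \ref{Interval}. Then $L(\Gamma)$ occurs in $M_i$ once if $i\in J$, and not at all otherwise.

Filter $D(\pi)$ by the images $Q_i$ of $\bigoplus_{l\in X,\,l\leq i}M_l$. The graded piece $Q_i/Q_{i-1}$ is a quotient of $M_i$ for $i\in X$, and is zero otherwise. Let $i\in J$ be different from $\min J$. Then $i-1\in J$, and $L(\Gamma)$ occurs in $N_{i-1}$ by Lemma \ref{Interval}. So it does not occur in $M_i/N_{i-1}$. By relation (b), $Q_i/Q_{i-1}$ is a quotient of $M_i/N_{i-1}$. Hence $L(\Gamma)$ can occur only in the piece with $i=\min J$, and there at most once.

(iii) Let $\rho$ be irreducible. A map $D(\pi)\to\rho$ is a family of maps $\lambda_i:M_i\to\rho$ that kills the relations (a) and (b). By Theorem \ref{Class}, each $\lambda_i$ vanishes on $R(\partial_i\Delta)$, and a non-zero $\lambda_i$ exists exactly when $\rho\cong L(\partial_i\Delta)$. So the relations (a) are killed automatically. By \eqref{Nj}, the relation (b) at a link $j$ imposes the following condition:
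\begin{itemize}
\item none, if $d_j\geq2$ and $d_{j+1}\geq2$;
\item $\lambda_j=0$, if $d_j=1<d_{j+1}$;
\item $\lambda_{j+1}=0$, if $d_{j+1}=1<d_j$;
\item $\lambda_j=-\lambda_{j+1}$, if $d_j=d_{j+1}=1$.
\end{itemize}
Different strings impose independent conditions. Suppose that a string contains a segment of degree at least $2$. Then the conditions say that $\lambda_i=0$ for its members of degree $1$, and they leave the other $\lambda_i$ free. Suppose instead that all its segments have degree $1$. Then the $M_i$ of the string coincide, and the conditions say that the $\lambda_i$ alternate in sign. So a non-zero family exists if and only if $\rho\cong L(\partial_i\Delta)$ for a removable $i$.
\end{proof}

\section{Proof of the key lemma}\label{SecKey}

It is enough to treat $r=1$. Indeed, $\sigma_{A_r}$ is a representation of the finite $p$-group $A_1/A_r$, whose augmentation ideal is nilpotent. So it vanishes if its coinvariants $\sigma_{A_1}$ do.

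Let $v$ be a supersingular vector that generates $\sigma$, and let $\chi$, $c_j$, $j_0$, $j_1$ be as in Definition \ref{DefSS}. Let $\mu$ be an $A_1$-invariant linear functional on $\sigma$. All congruences between indices in this section are modulo $d$.

\begin{notation}
A chain $\Lambda=g\Lambda^0$ determines the vector $gv$ up to a non-zero scalar. We call $\Lambda$ \emph{null} if $\mu(gv)=0$.
\end{notation}

The vectors $gv$ span $\sigma$, so we have to show that every chain is null.

\begin{notation}
Let $e$ be the last basis vector of $F^d$ and let $\phi$ be the last coordinate functional. Then $A_1=\{1+t\,e\otimes\phi\mid t\in\fp\}$. The \emph{position} of a chain $\Lambda$ is the pair of integers $(a,b)$ given by
$$a:=\max\{i\mid e\in\Lambda_i\},\qquad b:=\min\{i\mid\phi(\Lambda_i)\subset\fp\}.$$
\end{notation}

The argument rests on two lemmas. The first contains all that we use about $v$, and the second is linear algebra.

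\begin{lemma}\label{Rules}
A chain $\Lambda$ is null in each of the following cases.\\
(i) For some $j$, all the $j$-neighbours of $\Lambda$ are null.\\
(ii) All the $j_0$-neighbours of $\Lambda$, with at most one exception, are null.\\
(iii) The group $A_1\cap I_1(\Lambda)$ acts transitively on the $j_1$-neighbours of $\Lambda$.
\end{lemma}

\begin{lemma}\label{Moves}
Let $\Lambda$ be a chain with position $(a,b)$.\\
(i) Suppose that $a\not\equiv b$ and $a\not\equiv b-1$. Then the $a$-neighbours of $\Lambda$ have position $(a-1,b)$, and the $b$-neighbours have position $(a,b+1)$.\\
(ii) Suppose that $a\equiv b-1$. Then one $a$-neighbour has position $(a-1,b-1)$, and the others have position $(a-1,b)$.\\
(iii) Suppose that $a\equiv b$. Then the $a$-neighbours have position $(a-1,b+1)$, and $A_1\cap I_1(\Lambda)$ acts transitively on them.
\end{lemma}

\begin{proof}[Proof of the key lemma]
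Let $\Lambda$ have position $(a,b)$. Let $\delta\in\{0,\dots,d-1\}$ be the residue of $a-b$. The \emph{window} of $\Lambda$ is the set $\{b,b+1,\dots,b+\delta\}\subset\Z/d\Z$. It runs from $b$ to $a$.

\emph{Step 1. If $\delta\leq d-2$ and the window contains $j_1$, then $\Lambda$ is null.}

We use induction on $\delta$. If $\delta=0$, then $a\equiv b\equiv j_1$, and we apply Lemmas \ref{Moves}(iii) and \ref{Rules}(iii). If $\delta\geq1$, choose $j\in\{a,b\}$ with $j\not\equiv j_1$. By Lemma \ref{Moves}(i), the window of each $j$-neighbour is the window of $\Lambda$ with $j$ removed. These neighbours are null by induction. So $\Lambda$ is null by Lemma \ref{Rules}(i).

\emph{Step 2. If $\delta\leq d-2$, then $\Lambda$ is null.}

We again use induction on $\delta$. If $\delta\geq1$, the $a$-neighbours have $\delta$ smaller by one, and Lemma \ref{Rules}(i) applies. Let $\delta=0$. By Step 1 we may assume $a\not\equiv j_1$. By Lemma \ref{Moves}(iii), each $a$-neighbour has $\delta=d-2$, and its window consists of all the residues except $a$. This window contains $j_1$. So the neighbours are null by Step 1, and hence so is $\Lambda$.

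\emph{Step 3. If $\delta=d-1$, then $\Lambda$ is null.}

We use induction on the residue of $a-j_0$ in $\{0,\dots,d-1\}$. By Lemma \ref{Moves}(ii), all the $a$-neighbours but one have $\delta=d-2$, so they are null by Step 2. If $a\equiv j_0$, we conclude by Lemma \ref{Rules}(ii). Otherwise, the remaining neighbour has position $(a-1,b-1)$ and is null by induction. We then conclude by Lemma \ref{Rules}(i).
\end{proof}

\subsection{Proof of Lemma \ref{Rules}}

For every $g\in G_d$ we have
\begin{equation}\label{Panel}
c_j\,\mu(gv)=\sum_{c\in\cO/\fp}\mu(gu_j(c)n_jv).
\end{equation}
The sum has one term for each $j$-neighbour of $g\Lambda^0$. If $c_j=-1$, this gives (i) at once.

Let $c_j=0$, and suppose that all the $j$-neighbours of $\Lambda$ are null except possibly for one of them, $\Lambda'$. Apply \eqref{Panel} with $g\Lambda^0=\Lambda'$. The $j$-neighbours of $\Lambda'$ are $\Lambda$ and the other $q-1$ $j$-neighbours of $\Lambda$. Hence $\Lambda$ is null. This proves (ii) and the rest of (i).

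For (iii), write $\Lambda=g\Lambda^0$ and $\mu':=\mu\circ g$. Take $j=j_1$, and drop it from $u_j$, $h_j$ and $n_j$. The functional $\mu'$ is invariant under a subgroup $S\subset I_1$ that acts transitively on the $j$-neighbours of $\Lambda^0$. For $c\in\cO$ choose $s\in S$ with $sn\Lambda^0=u(c)n\Lambda^0$. The element $n^{-1}s^{-1}u(c)n$ lies in the pro-$p$ group $I\cap n^{-1}I_1n$, so it fixes $v$. Therefore
$$\mu'(u(c)nv)=\mu'(snv)=\mu'(nv)\qquad\text{for all }c\in\cO.$$
Now \eqref{Panel} gives $c_j\mu'(v)=q\,\mu'(nv)=0$. If $c_j=-1$, we are done.

Otherwise $T_jv=0$, and $\chi\circ h$ is a non-trivial character of $(\cO/\fp)^\times$. We have $n^2=h(-1)$, and for $c\in\cO^\times$
$$n\,u(c)\,n=u(-c^{-1})\,n\,h(-c)\,u(-c^{-1}).$$
Applying $\mu'$ to the equation $nT_jv=0$, we obtain
$$\chi(h(-1))\,\mu'(v)+\mu'(nv)\sum_{c\in(\cO/\fp)^\times}\chi(h(-c))=0.$$
The character sum vanishes, so $\mu'(v)=0$. \qed

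\subsection{Proof of Lemma \ref{Moves}}

Since $\phi(e)=1$, we have $a<b$. Also $\phi(\Lambda_{b-d})=\varpi^{-1}\phi(\Lambda_b)\subset\cO$ and $\phi(\Lambda_{b-1})\not\subset\fp$. Hence
\begin{equation}\label{phi}
\phi(\Lambda_i)=\cO\qquad\text{for }b-d\leq i<b.
\end{equation}
Let $\Lambda'$ be a $j$-neighbour of $\Lambda$, with position $(a',b')$.

The integer $a$ is characterized by the conditions $e\in\Lambda_a$ and $e\notin\Lambda_{a+1}$. So $a'=a$ if $j\not\equiv a,a+1$. If $j\equiv a$, then $\Lambda'_a\cap\Lambda_a=\Lambda_{a+1}$. Hence $e\notin\Lambda'_a$, and $a'=a-1$.

In the same way, $b'=b$ if $j\not\equiv b-1,b$. If $j\equiv b$, then $\Lambda'_b+\Lambda_b=\Lambda_{b-1}$. Hence $\phi(\Lambda'_b)\not\subset\fp$, and $b'=b+1$.

Now let $j\equiv b-1$. By \eqref{phi}, $\phi$ induces a linear form on the plane $\Lambda_{b-2}/\Lambda_b$ which is non-zero on the line $\Lambda_{b-1}/\Lambda_b$. Exactly one neighbour corresponds to the kernel of this form, and it has $b'=b-1$. The others have $b'=b$. This proves all the assertions about positions.

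Finally, suppose that $a\equiv b$. Then $b=a+md$ with $m\geq1$, and the vector $e':=\varpi^me$ lies in $\Lambda_b\setminus\Lambda_{b+1}$. For $t\in\cO$ put $\gamma_t:=1+t\,e'\otimes\phi$. It lies in $A_1$ because $m\geq1$. By \eqref{phi},
$$(\gamma_t-1)\Lambda_i\subset\Lambda_b\subset\Lambda_{i+1}\qquad\text{for }b-d\leq i<b.$$
By periodicity, $\gamma_t\in I_1(\Lambda)$. For $y\in\Lambda_{b-1}\setminus\Lambda_b$ we have $\gamma_ty=y+t\phi(y)e'$, and $\phi(y)$ is a unit. So the $\gamma_t$ act transitively on the lines of $\Lambda_{b-1}/\Lambda_{b+1}$ other than $\Lambda_b/\Lambda_{b+1}$. These lines correspond to the $a$-neighbours. \qed

\section{Banach representations and proof of Theorem \ref{Banach}}

We use two standard facts about unitary Banach representations of $G_n$. First, such a representation is admissible if and only if a reduction of it is admissible; the admissible ones form an abelian category, in which maps have closed image (see \cite[\S3]{ST}). Second, any two invariant open bounded lattices are commensurable. So if one reduction has finite length, then all of them do, with the same composition factors and multiplicities.

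Put $Z_1:=\{t\cdot1_n\mid t\in1+\fp\}\subset G_n$. This group acts on $\Sigma$ by a continuous character $\omega$. The reduction of $\omega$ is trivial, because $Z_1$ is pro-$p$. Let $\cD$ be the quotient of $\Pi$ by the closed span of the vectors $zx-\omega(z)x$, for $z\in Z_1$ and $x\in\Pi$. Every continuous $G_n$-map $\Pi\to\Sigma$ factors through $\cD$.

Let $\cD^\circ\subset\cD$ be the image of $\Pi^\circ$. Denote the reductions of these two lattices by $\overline\cD$ and $\overline\Pi$. Then $\overline\cD$ is a quotient of $\overline\Pi_{Z_1}$.

For an irreducible admissible representation $\tau$ of $G_{n+1}$ we have $\tau_{Z_1}=D(\tau)$, since the scalars in $1+\fp$ act trivially on $\tau$. Coinvariants are right exact. So $\overline\cD$ has a filtration with $l$ steps, each of which is a quotient of such a $D(\tau)$. By Theorem \ref{main}(ii), $\overline\cD$ has finite length and admissible composition factors, and each factor occurs at most $l$ times. In particular $\cD$ is admissible.

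Suppose that there are $m$ linearly independent continuous $G_n$-maps $\cD\to\Sigma$. The representation $\Sigma$ is a simple object with endomorphism ring $E$, so the resulting map $\cD\to\Sigma^m$ is surjective. The image of $\cD^\circ$ is then an open bounded lattice in $\Sigma^m$, and its reduction is a quotient of $\overline\cD$. This reduction has the same composition factors as the sum of $m$ copies of a reduction of $\Sigma$. Hence some composition factor occurs at least $m$ times in $\overline\cD$, and $m\leq l$. \qed

\section{Appendix: invariant distributions}\label{SecDist}

For completeness we prove the analogue over $C$ of the theorem on distributions in \cite{AG}. A distribution is a linear functional on the space of locally constant compactly supported $C$-valued functions.

\begin{proposition}
Let $\xi$ be a $C$-valued distribution on $G_{n+1}$ that is invariant under conjugation by $G_n$. Then $\xi$ is supported on
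$$Z:=\{\diag(t\cdot1_n,t')\mid t,t'\in F^\times\}.$$
In particular, transposition fixes $\xi$.
\end{proposition}

\begin{proof}
Let $K\subset G_n$ be an open pro-$p$ subgroup, acting on $G_{n+1}$ by conjugation. A matrix with finite orbit commutes with an open subgroup $K'\subset K$. The matrices $\gamma-1$ with $\gamma\in K'$ span the whole upper left $n\times n$ block, so such a matrix lies in $Z$. By Lemma \ref{Loc}, $\xi$ is supported on $Z$. Transposition fixes $Z$ pointwise.
\end{proof}

\end{document}
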